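\documentclass[11pt]{article}
\usepackage[a4paper,vmargin={3cm,3cm},hmargin={2.1cm,2.1cm}]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Top}{\operatorname{Top}}
\newcommand{\vphi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}

\title{Critical parking on random trees\\ is a function of the Brownian tree}
\author{Claude}
\date{Autonomous unpublished manuscript}

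\begin{document}
\maketitle

\begin{abstract}
We determine the scaling limit of the parking process on a critical Galton--Watson tree with $n$ vertices, simultaneously at all vertices and at all times of the critical window. A vertex may carry any bounded number of spots, and the numbers of children and of cars need only have third moments. With distances divided by $n^{1/2}$ and fluxes by $n^{1/3}$, the limit is the Brownian tree carrying a universal field. We prove that this field is a \emph{deterministic function of the Brownian tree}. In particular, two independent critical configurations of cars on the same tree create the same flux at every vertex, up to $o(n^{1/3})$. As an application, the sizes of the large critical clusters can be read from the Brownian tree alone.
\end{abstract}

\section{Introduction}

In the parking process on a rooted tree, cars land on the vertices and drive towards the root until they meet a free spot. The model goes back to Konheim and Weiss \cite{KW66} for the line and to Lackner and Panholzer \cite{LP16} for random trees. On critical Galton--Watson trees it has a phase transition \cite{LP16,GP19}, which was located in general by Curien and H\'enard \cite{CH22}. Contat \cite{Co22} proved that the transition is sharp, and that away from it the clusters behave like those of the Erd\H{o}s--R\'enyi graph.

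What remains is the critical regime, whose scaling limit and near-critical dynamics are put forward in \cite[Section 5]{CH22}. Two parts of the picture are known. For uniform cars on Cayley trees, Contat and Curien \cite{CC23} found the limit of the outgoing flux and of the cluster sizes, through a coupling with a frozen random graph (extended to prescribed degrees in \cite{Co23}). This coupling does not preserve distances. On the geometric side, they proved in \cite{CC25} that one fully parked tree, with bounded degrees, arrivals and capacities and conditioned on a large flux, converges to a self-similar Markov tree; see also \cite{Ch21} and \cite[Section 8.3]{BCR}. To our knowledge, the limit of the whole tree together with its flux was not known in any model.

We obtain this limit for a general class of models, including those with several spots per vertex, for which no formula for the threshold is known. Our main finding is that the limit contains no randomness other than that of the tree.

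\paragraph{Phase transition with general capacities.}
Let $(N,Q,L)$ be nonnegative integer random variables with an arbitrary joint law such that, for some constant $K$,
\begin{equation}\label{H}\tag{$H$}
\E[N]=1,\qquad \Sigma^2:=\operatorname{Var}(N)>0,\qquad \E[N^3+L^3]<\infty,\qquad Q\leq K .
\end{equation}
In the Galton--Watson tree $\cT$, each vertex $x$ receives an independent copy of this triple: it has $N_x$ children, $Q_x$ spots and $L_x$ cars at time $0$. Further cars then land on each vertex according to independent Poisson processes of rate $1$. We write $\cT_n$ for $\cT$ conditioned to have $n$ vertices (along the possible values of $n$), $\varnothing$ for the root, and $\Top(x)$ for the subtree of the descendants of $x$.

Let $\xi_x(t)$ be the number of cars that have landed on $x$ by time $t$, minus $Q_x$. The \emph{flux} $\vphi_x(t)$, i.e.~the number of cars leaving $x$, is given by
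\[ \vphi_x(t)=Y_x(t)^+,\qquad Y_x(t)=\xi_x(t)+\sum_{y\text{ child of }x}\vphi_y(t). \]
There are $Y_x(t)^-\leq K$ free spots at $x$, and $x$ is \emph{full} if $Y_x(t)\geq0$. Without an index, $\xi,Y,\vphi$ refer to the root of $\cT$. Put
\[ \Delta(t)=\E[N\xi(t)]+\Sigma^2\,\E[\vphi(t)]\in[t-K,\infty],\qquad t_c=\sup\{t\geq0:\Delta(t)\leq0\}. \]
We always assume that $\Delta(0)\leq0$, which holds for instance if $L=0$, and that $\vphi(t_c)$ is not almost surely constant, which is automatic if $t_c>0$.

\begin{theorem}[Phase transition]\label{PT}
We have $\Delta(t_c)=0$. In $\cT_n$, the ratio $\vphi_\varnothing(t)/n$ converges in probability to a constant $c(t)$, which vanishes if and only if $t\leq t_c$. Moreover, with $m=\E[\vphi(t_c)]$,
\[ b^3:=\E\big[(\xi(t_c)+mN)^3\big]-m^3+\E\big[(Y(t_c)^-)^3\big]>0. \]
\end{theorem}

In the setting of \cite{Co22}, where $Q=1$, Theorem 1 of that paper gives $\Delta(0)=-\sqrt\Theta$ when its parameter $\Theta$ is nonnegative. Its critical models thus correspond to $t_c=0$. Besides $b$, we need a constant $\kappa>0$, defined in \eqref{kappa} and equal to $1+\E[Y(t_c)]$ when $Q=1$. For Cayley trees ($N$ Poisson, $Q=1$, $L=0$) we have $t_c=1/2$ and $b=\kappa=1$.

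\paragraph{Scaling limit of the flux.}
Let $\I=\R$ if $t_c>0$ and $\I=[0,\infty)$ if $t_c=0$. For $x\in\cT_n$ and $\lambda\in\I$, set
\[ t_n(\lambda)=\Big(t_c+\frac{b^2}{2\kappa}\,\lambda n^{-1/3}\Big)^+,\qquad F_{n,x}(\lambda)=\frac{\vphi_x(t_n(\lambda))}{b\,n^{1/3}}. \]
We view $F_{n,x}$ as an element of the space $\cC$ of continuous functions on $\I$, with locally uniform convergence, by interpolating linearly between its jumps. This changes it by at most $b^{-1}n^{-1/3}$.

List the vertices of $\cT_n$ as $x_0,\dots,x_{n-1}$ in depth-first order, put $x_n=\varnothing$, and let $H_n(r)$ be $\Sigma n^{-1/2}$ times the height of $x_{\lfloor nr\rfloor}$. Then $H_n$ converges in law, uniformly on $[0,1]$, to twice the normalized Brownian excursion \cite{Al93,MM03}. We denote this limit by $\be$, the Brownian tree that it codes by $\cT_\be$, its root by $\rho$, and the projection by $\pi:[0,1]\to\cT_\be$.

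\begin{theorem}[Parking on the Brownian tree]\label{Main}
There is a family $(\Phi_y)_{y\in\cT_\be}$ of nonnegative, nondecreasing convex functions of $\lambda$, which is a measurable function of $\be$ and does not depend on the law of $(N,Q,L)$, with the following property. The closure $\Gamma$ of $\{(y,\Phi_y):y\in\cT_\be\}$ in $\cT_\be\times\cC$ is compact, and on any probability space on which $H_n\to\be$ in probability,
\[ \big\{(\pi(i/n),F_{n,x_i}):0\leq i<n\big\}\xrightarrow[n\to\infty]{(\P)}\Gamma\qquad\text{and}\qquad F_{n,\varnothing}\xrightarrow[n\to\infty]{(\P)}\Phi_\rho, \]
where the first convergence is for the Hausdorff distance.
\end{theorem}

Along the branch joining a uniform point to the root, $\Phi(\lambda)$ is a reflected L\'evy bridge with an explicit exponent, built from a $3/2$-stable process when $\lambda=0$. The flux along this branch converges in the Skorokhod sense (Propositions \ref{Levy} and \ref{Branch}).

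One might expect the cars to leave a trace in the limit: a critical cluster has about $n^{2/3}$ vertices, and the number of cars landing on a set of this size fluctuates by $n^{1/3}$, which is the order of the flux. Theorem \ref{Main} says that they leave none. Here is a purely discrete form of this statement.

\begin{corollary}[The tree decides]\label{Same}
Realize two parking processes on the same tree $\cT_n$, for instance independently given the tree. Their laws of spots and cars may differ. Let $F_{n,x}$ and $F'_{n,x}$ be their fluxes, each rescaled with its own constants $t_c,b,\kappa$. Then, locally uniformly in $\lambda$ where both are defined,
\[ \max_{x\in\cT_n}\big|F_{n,x}(\lambda)-F'_{n,x}(\lambda)\big|\xrightarrow[n\to\infty]{(\P)}0. \]
\end{corollary}

The proof has two main steps. In Section \ref{SecWalk} we show that, near criticality, the equation for the Laplace transform of the flux reduces to a cubic with one unknown coefficient, and that convexity forces this cubic to have a double root. This is an asymptotic, real-variable version of the quadratic method (see \cite{BMJ06}, and \cite{GP19,Ch21,Co22} for generating functions in parking), and it requires no exact solution. In Section \ref{SecLimit} we follow the bivariate uniqueness strategy of Aldous and Bandyopadhyay \cite{AB05} and compare two limiting fluxes on the same tree. The key point, Proposition \ref{Unique}, is that any disagreement between them would make a certain scale-invariant quantity vary with the scale.

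\paragraph{Critical geometry.}
The \emph{clusters} of $\cT_n$ are the components obtained by keeping the edge from each full vertex to its parent. Let $S_{n,j}(\lambda)$ be the total size of the $j$ largest clusters at time $t_n(\lambda)$. In $\cT_\be$, say that $y$ and $z$ are in the same cluster at time $\lambda$ if the infimum of $\Phi(\lambda)$ on the segment $[y,z]$ is positive. The \emph{mass} of such a cluster is the supremum over its points of the left derivative $\partial^-\Phi_y(\lambda)$. Let $S_j(\lambda)$ be the supremum of the total mass of at most $j$ distinct clusters.

\begin{corollary}[Critical geometry]\label{Geom}
In the setting of Theorem \ref{Main}, for all $j\geq1$ and all but countably many $\lambda\in\I$,
\[ \frac{b}{2\kappa}\,n^{-2/3}S_{n,j}(\lambda)\xrightarrow[n\to\infty]{(\P)}S_j(\lambda). \]
The same holds for the connected components of full vertices considered in \cite{Co22}.
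\end{corollary}

On Cayley trees there are $n/2+\lambda n^{2/3}/2+O_\P(\sqrt n)$ cars at time $t_n(\lambda)$. By \cite[Theorem 1]{CC23}, the cluster sizes divided by $n^{2/3}$ then converge to the masses of the frozen multiplicative coalescent, with its frozen particles merged into one, and the rescaled outgoing flux converges to half the time integral of the frozen mass. This identifies the laws of the $S_j$ and of $\Phi_\rho$. It also shows that this coalescent, built from the Erd\H{o}s--R\'enyi graph, can be realized as a function of the Brownian tree. We do not address \cite[Conjecture 1]{CC23}, which concerns one cluster conditioned on its exact size.

\section{Phase transition and the walk along a branch}\label{SecWalk}

Throughout, $C$ denotes a finite constant that may change from line to line. Let $\varpi$ be the greatest common divisor of the support of $N$. We use the following standard facts (see \cite{Ja16}), which extend to trees decorated with spots and cars.
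\begin{itemize}
\item[(F1)] $\P(|\cT|=n)\sim\varpi\,n^{-3/2}/(\Sigma\sqrt{2\pi})$ along $n\in1+\varpi\mathbb Z$.
\item[(F2)] The mean number of $x\in\cT_n$ with $k$ children is at most $Cn\,\P(N=k)$. If $A$ is a set of trees of size at most $n/2$, the mean number of $x\in\cT_n$ with $\Top(x)\in A$ is at most $Cn\,\P(\cT\in A)$.
\item[(F3)] For bounded $g$, the average of $g(\Top(x))$ over $x\in\cT_n$ tends to $\E[g(\cT)]$ in probability.
\end{itemize}

\subsection{The critical time}

Let $\cT(h)$ be the following tree with a spine $v_0,\dots,v_h$, rooted at $v_h$. The subtree $\Top(v_0)$ is a copy of $\cT$. Independently, each $v_i$ with $i\geq1$ gets a triple $(\hat N,\hat Q,\hat L)$ whose law is biased by $N$. A uniformly chosen child of $v_i$ is $v_{i-1}$, and the others carry independent copies of $\cT$. The many-to-one formula reads
\begin{equation}\label{M21}
\E\Big[\sum_{x\in\cT}g(\cT,x)\Big]=\sum_{h\geq0}\E\big[g(\cT(h),v_0)\big]\qquad(g\geq0).
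\end{equation}
Let $\zeta_i(t)$ be $\xi_{v_i}(t)$ plus the fluxes of the $\hat N-1$ copies of $\cT$ grafted on $v_i$, and let $\omega_i$ be $1$ plus their total size. The \emph{steps} $(\zeta_i(\cdot),\omega_i)$ are i.i.d., and
\begin{equation}\label{Lindley}
Y_{v_i}(t)=Y_{v_{i-1}}(t)^++\zeta_i(t),\qquad\zeta_i(t)\geq-K,\qquad\E[\zeta_i(t)]=\Delta(t).
\end{equation}
Let $M_x(t)$ count the $y\in\Top(x)$ such that all vertices of the path from $y$ to $x$, except possibly $x$, are full. These are exactly the vertices on which a new car increases $Y_x$. As in \cite{CH22,Co22}, we combine this observation with \eqref{M21} to differentiate in $t$.

\begin{proof}[Proof of the first two claims of Theorem \ref{PT}]
Monotone convergence gives $\Delta(t_c)\leq0$. Suppose that $\Delta(t_c)<0$. Let $\vphi^h$ be the flux at the root after the vertices above height $h$ are deleted, and define $\Delta_h$ from $\vphi^h$ as $\Delta$ is defined from $\vphi$. The function $t\mapsto\E[\vphi^h(t)]$ is Lipschitz, and its derivative is $\E[M_\varnothing;Y\geq0]$, computed in the truncated tree. By \eqref{M21} and monotonicity in $h$, this is at most the mean time needed to become negative by a walk started from a copy of $\vphi^h(t)$, whose steps are at least $-K$ and have mean $\Delta_h(t)$. If $\Delta_h(t)<0$, then $\E[\vphi^h(t)]\leq K/\Sigma^2$, and Wald's identity gives $\Delta_h'(t)\leq1+C/|\Delta_h(t)|$. Since $\Delta_h(t_c)\leq\Delta(t_c)<0$, we get $\Delta_h(t_c+\eps)\leq0$ for some $\eps>0$ independent of $h$. Letting $h\to\infty$ contradicts the definition of $t_c$. Hence $\Delta(t_c)=0$.

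Let $\tau_t\geq0$ be the first time at which the walk $Y_{v_0}(t)+\zeta_1(t)+\dots+\zeta_i(t)$ is negative, and let $-O_t\in\{-K,\dots,-1\}$ be its value then. By \eqref{M21}, $\E[M_\varnothing\,g(Y^-);Y<0]=\E[g(O_t);\tau_t<\infty]$ at time $t$. Hence the functions $r_k(t)=\E[(Y(t)^-)^k]$ are Lipschitz, and almost everywhere
\[ r_1'(t)=-\P(\tau_t<\infty),\qquad r_2'(t)=-\E[2O_t-1;\tau_t<\infty]. \]
In any finite tree, $\vphi_\varnothing=\sum_x(\xi_x+Y_x^-)$. By (F3), and by (F2) to truncate $\xi_x$, the law of large numbers holds with $c(t)=\E[\xi(t)]+r_1(t)$. If $t\leq t_c$, then $\E[\vphi(t)]<\infty$, and taking means in $\vphi=Y+Y^-$ gives $c(t)=0$. If $t>t_c$, the walk has positive drift, so $c'(t)=\P(\tau_t=\infty)>0$.
\end{proof}

At time $t_c$ the steps are centered. They are not constant, since $\vphi(t_c)$ is not and $\P(\hat N\geq2)>0$. So $\tau_{t_c}<\infty$ almost surely, and we can define
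\begin{equation}\label{kappa}
\kappa=\E[Y(t_c)]+\E[O_{t_c}]\geq\P(Y(t_c)\geq0)>0.
\end{equation}
The laws of $Y(t)$ and $\zeta_1(t)$ are continuous in $t$ for the total variation distance. Writing $r_k=r_k(t_c)$, we deduce that as $\theta\to0$,
\begin{equation}\label{deriv}
c(t_c+\theta)=o(\theta),\qquad r_2(t_c+\theta)=r_2-(2\E[O_{t_c}]-1)\,\theta+o(\theta).
\end{equation}

\subsection{A cubic equation for the Laplace transform}

For times $t_1\leq\dots\leq t_d$ and $s_1,\dots,s_d,q\geq0$, define $w$, $S$ and $v$ by
\[ e^{-w}=\E\big[e^{-q|\cT|-\sum_js_j\vphi(t_j)}\big],\qquad S=s_1+\dots+s_d,\qquad v=w-mS. \]
The function $v$ is concave in $(s_1,\dots,s_d,q)$. The branching property at the root gives
\begin{equation}\label{EQ}\tag{EQ}
\E\big[e^{-q-\sum_js_j\xi(t_j)-wN}\big]-e^{-w}=\E\Big[\big(e^{\sum_js_jY(t_j)^-}-1\big)\,e^{-q|\cT|-\sum_js_j\vphi(t_j)}\Big].
\end{equation}
For $d=1$ and $q=0$, the right-hand side equals $\sum_{k\geq1}r_k(t_1)S^k/k!$.

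Write $\xi_c=\xi(t_c)$, so that $\E[N\xi_c]=-\Sigma^2m$ and $\E[\xi_c]=-r_1$. As $S,w\downarrow0$, Taylor's formula gives
\begin{equation}\label{Taylor}
\E[e^{-S\xi_c-wN}]-e^{-w}=r_1S+\frac{\E[\xi_c^2]-\Sigma^2m^2}{2}S^2+\frac{\Sigma^2}{2}v^2-\frac{\E[(S\xi_c+wN)^3]-w^3}{6}+\mathrm{Rem}.
\end{equation}
Here $\mathrm{Rem}=o(S^3+w^3)$ by \eqref{H}. Also $\mathrm{Rem}\geq-w^4/24$, because $e^{-x}$ lies above its Taylor polynomial of degree three.

\begin{proof}[Proof of the last claim of Theorem \ref{PT}]
Take $d=1$, $q=0$ and $t_1=t_c$, so that $v=o(S)$. The terms of order $S^2$ in \eqref{EQ} give
\begin{equation}\label{r2}
r_2=\E[\xi_c^2]-\Sigma^2m^2,
\end{equation}
and the lower bound on $\mathrm{Rem}$ then gives $\Sigma^2v^2\leq b^3S^3/3+O(S^4+S^2|v|)$.

Suppose that $b^3\leq0$. Then $v=O(S^2)$, so $\E[\vphi(t_c)^2]<\infty$, and the centered steps $\zeta_i(t_c)$ have a finite positive variance. In $\cT(h)$, the flux at the root is at least $\zeta_1+\dots+\zeta_h$, so it exceeds $\sqrt h$ with probability bounded away from $0$. The number $X_h$ of vertices of $\cT(h)$ at height $h$ has mean $1+\Sigma^2h$. By \eqref{M21} and Markov's inequality, for large $h$,
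\[ \P\big(\vphi(t_c)\geq\sqrt h\big)\geq\E\big[X_h^{-1};\vphi_{v_h}(t_c)\geq\sqrt h\big]\geq\frac1{Ch}. \]
Summing over $h$ gives $\E[\vphi(t_c)^2]=\infty$, a contradiction.
\end{proof}

\begin{lemma}[The cubic]\label{Cubic}
Let $\eps\to0$, with $\theta_j:=t_j-t_c=O(\eps)$, $s_j=O(\eps)$ and $q=O(\eps^3)$. There are $A_0$ and $A_1$, depending on all the parameters except $s_1$, such that uniformly
\[ \Sigma^2v^2=\frac{b^3}{3}S^3-2\kappa\theta_1S^2+A_1s_1+A_0+o(\eps^3). \]
\end{lemma}

\begin{proof}
We first show that $v=o(\eps)$. If $d=1$ and $q=0$, then $w\to0$, and expanding \eqref{EQ} to second order with \eqref{r2} gives $\Sigma^2v^2/2=c(t_1)S+o(S^2+w^2)$. So $v=o(\eps)$ by \eqref{deriv}. If $S=0$, then \eqref{EQ} gives
\begin{equation}\label{size}
\Sigma w\sim\sqrt{2q}\qquad\text{as }q\downarrow0.
\end{equation}
The general case follows from these two, since
\begin{equation}\label{sandwich}
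\E[1-e^{-S\vphi(t_1)}]\leq1-e^{-w}\leq\E[1-e^{-S\vphi(t_d)}]+\E[1-e^{-q|\cT|}].
\end{equation}
Put $\bar s=S-s_1$ and $V=q|\cT|+\sum_{j\geq2}s_j\vphi(t_j)$. The same two cases give
\begin{equation}\label{Vsmall}
\E[1-e^{-V};Y(t_1)<0]\leq\E[1-e^{-q|\cT|}]+\E[e^{-\bar s\vphi(t_1)}-e^{-\bar s\vphi(t_d)}]=o(\eps).
\end{equation}

Write $\equiv$ for equality up to an affine function of $s_1$ and an error $o(\eps^3)$. Since the later arrivals are Poisson, the first expectation in \eqref{EQ} is $e^{-a}\,\E[e^{-S\xi_c-wN}]$, where $a=\theta_1(1-e^{-S})+a_0$ and $a_0=O(\eps^2)$ does not depend on $s_1$. Moreover $\E[e^{-S\xi_c-wN}]=1-S\,\E[Y(t_c)]+o(\eps)$. By \eqref{Taylor} and \eqref{r2}, the left-hand side of \eqref{EQ} is therefore
\[ \equiv\ \frac{r_2}{2}S^2+\frac{\Sigma^2}{2}v^2-\frac{b^3-r_3}{6}S^3+\theta_1\Big(\frac12+\E[Y(t_c)]\Big)S^2. \]
On the right-hand side, only the event $\{Y(t_1)<0\}$ contributes, because $Y$ is nondecreasing in time. On this event $\vphi(t_1)=0$, so $s_1$ appears only in the factor $e^{s_1Y(t_1)^-}$. Expand this factor, then use \eqref{Vsmall} and $\P(Y(t_j)\neq Y(t_c))\to0$. The right-hand side is
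\[ \equiv\ \frac{s_1^2}{2}\big(r_2(t_1)+\bar s\,r_3\big)+\frac{s_1^3}{6}r_3\ \equiv\ \frac{r_2(t_1)}{2}S^2+\frac{r_3}{6}S^3. \]
We conclude with \eqref{deriv} and \eqref{kappa}.
\end{proof}

\begin{lemma}[An a priori bound]\label{Apriori}
There is $C$ such that, for $d=1$ and $q=0$, we have $v\leq S^{3/2}$ whenever $C|\theta_1|\leq S\leq1/C$.
\end{lemma}

\begin{proof}
Write $v=v(S,\theta_1)$. If the claim fails, there are $\eps_k\to0$ and $\theta^{(k)}=o(\eps_k)$ with $v(\eps_k,\theta^{(k)})>\eps_k^{3/2}$. For fixed $S>0$ we have $v(S,\theta^{(k)})\to v(S,0)$, which is nonpositive by Jensen's inequality. So we can increase $\eps_k$, keeping $\eps_k\to0$, until $v(\eps_k,\theta^{(k)})=\eps_k^{3/2}$.

The concave functions $g_k(s)=\eps_k^{-3/2}v(s\eps_k,\theta^{(k)})$ satisfy $g_k(0)=0$ and $g_k(1)=1$. By Lemma \ref{Cubic}, $g_k(s)^2\to Bs+b^3s^3/(3\Sigma^2)$ locally uniformly, for a constant $B$ which must be nonnegative. This limit has no positive zero, so $g_k$ converges to its positive square root. That root grows like $s^{3/2}$, which contradicts concavity.
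\end{proof}

\subsection{Scaling limit of the walk}

\begin{prop}[A universal L\'evy process]\label{Levy}
Let $\lambda_1\leq\dots\leq\lambda_d$ be in $\I$. In the Skorokhod topology,
\[ \Bigg(\sum_{i\leq\ell\sqrt n/\Sigma}\Big(\frac{\zeta_i(t_n(\lambda_1))}{bn^{1/3}},\dots,\frac{\zeta_i(t_n(\lambda_d))}{bn^{1/3}},\frac{\omega_i}{n}\Big)\Bigg)_{\ell\geq0}\xrightarrow[n\to\infty]{(d)}\big(Z_\ell(\lambda_1),\dots,Z_\ell(\lambda_d),W_\ell\big)_{\ell\geq0}. \]
The limit is a L\'evy process without negative jumps. Its exponent $\psi=\log\E[e^{-\sum_js_jZ_1(\lambda_j)-qW_1}]$ is determined by the following recursion. For $d=0$, $\psi=-\sqrt{2q}$. If the exponent $\bar\psi$ for $(\lambda_2,\dots,\lambda_d)$ is negative at $(s_2,\dots,s_d,q)$, then
\begin{equation}\label{psi}
\psi=(s_1-\alpha)\sqrt{\frac{s_1+\beta}{3}},
\end{equation}
where $(\alpha,\beta)$ is the unique positive solution of $\beta-2\alpha=3(s_2+\dots+s_d-\lambda_1)$ and $\alpha^2\beta=3\bar\psi^2$.
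\end{prop}

\begin{proof}
Put $\eps=n^{-1/3}$ and fix $s_2,\dots,s_d,q\geq0$. Let $f_n(s)$ be the value of $-\Sigma\sqrt n\,v$ for the times $t_n(\lambda_j)$ and the parameters $(\eps s/b,\eps s_2/b,\dots,\eps s_d/b,\eps^3q)$. The Laplace transform of one step is the first expectation in \eqref{EQ} with an extra factor $Ne^{w}$. With these parameters it equals
\begin{equation}\label{step}
1-\Sigma^2v+O(\eps^2)=1+\frac{\Sigma}{\sqrt n}\big(f_n(s)+o(1)\big).
\end{equation}
We prove by induction on $d$ that the marginal at $\ell=1$ converges in law, and that $f_n\to\psi$ for all nonnegative parameters. The functional convergence follows because the steps are i.i.d.\ \cite{Ka02}. The case $d=0$ is \eqref{size}.

By induction $f_n(0)\to\bar\psi$. The function $f_n$ is convex, and Lemma \ref{Cubic} gives, locally uniformly in $s\geq0$,
\[ f_n(s)^2=\bar\psi^2+B_ns+(s_2+\dots+s_d-\lambda_1)s^2+\frac{s^3}{3}+o(1). \]
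In particular $B_n$ is bounded below. By Lemma \ref{Apriori}, \eqref{size} and \eqref{sandwich}, the sequence $f_n(s)$ is bounded below for each large $s$. If $B_n\to\infty$ along a subsequence, then for such $s$ we would have $f_n(s)\to+\infty$ and $f_n(2s)/f_n(s)\to\sqrt2$. This contradicts $f_n(2s)\geq2f_n(s)-f_n(0)$. So $B_n$ is bounded, and the $f_n$ are locally bounded.

Suppose that $\bar\psi<0$. Any subsequential limit $f$ of $f_n$ is convex and negative near $0$, and $f^2$ is a cubic polynomial. Since $-s^{3/2}$ has no affine minorant, $f$ is eventually positive. So it vanishes at some $\alpha>0$, which is a double root of the cubic because the cubic is nonnegative on $\R_+$. Thus $f^2=(s-\alpha)^2(s+\beta)/3$. The constant and quadratic coefficients give the two equations for $(\alpha,\beta)$. Their positive solution is unique, because $\beta$ increases with $\alpha$ in the first and decreases in the second. Hence $f_n$ converges to \eqref{psi}.

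By \eqref{step}, the Laplace transforms of the marginals are bounded at every point of $\R_+^{d+1}$, which controls the lower tails. For $d=1$ they converge for all $s\geq0$ and $q>0$, to a limit which tends to $1$ as $s\downarrow0$ and then $q\downarrow0$. This gives tightness for $d=1$, hence for all $d$. Along any weakly convergent subsequence, the Laplace transforms converge on $\R_+^{d+1}$ by uniform integrability. Their limit is prescribed where $\bar\psi<0$, which includes an open set (take $q>0$ and $s_2,\dots,s_d$ small). By analyticity, the limit law is unique.
\end{proof}

Write $\psi_\lambda(s,q)$ and $\Pi_\lambda(\dd x,\dd\sigma)$ for the exponent and the L\'evy measure of $(Z(\lambda),W)$. For $q>0$, formula \eqref{psi} shows that $\psi_\lambda(\cdot,q)$ is analytic near $0$ and that
\begin{equation}\label{scaling}
\psi_\lambda(s,q)^2=2q+\frac{\alpha^2-2\alpha\beta}{3}s-\lambda s^2+\frac{s^3}{3},\qquad\psi_\lambda(s,q)=q^{1/2}\,\psi_{\lambda q^{-1/3}}(sq^{-1/3},1).
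\end{equation}
Hence $\Pi_\lambda(x^ke^{-q\sigma})<\infty$ for all $k\geq2$, and $\partial_s^k\psi_\lambda(0,q)=O(q^{1/2-k/3})$ as $q\to\infty$. With $k=2$, the L\'evy--Khintchine formula shows that there is no Gaussian part and that $\Pi_\lambda(\sigma=0)=0$. With $k=4$ and $q=1/\eta$, it shows that for each $\delta>0$,
\begin{equation}\label{56}
\Pi_\lambda(x\geq\delta,\ \sigma\leq\eta)=O(\eta^{5/6})\qquad\text{as }\eta\downarrow0.
\end{equation}
Finally, $\beta\sim2\alpha$ as $q\to\infty$, so that
\begin{equation}\label{psi1}
\partial_s\psi_\lambda(0,q)>0\qquad\text{for large }q.
\end{equation}

\section{Scaling limit for the parking process}\label{SecLimit}

\subsection{Two uniform estimates}

The first estimate is a two-sided form of the sprinkling argument of \cite{Co22}. Put
\[ \fm_{n,x}(\lambda)=\frac{b}{2\kappa}\,n^{-2/3}M_x(t_n(\lambda)), \]
which is nondecreasing in $\lambda$.

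\begin{lemma}[Sprinkling]\label{Sprinkle}
Fix a compact subinterval of $\I$. With probability tending to $1$, for all $x\in\cT_n$ and all $\lambda<\lambda'$ in this interval,
\[ \Big|F_{n,x}(\lambda')-F_{n,x}(\lambda)-\int_\lambda^{\lambda'}\fm_{n,x}\Big|\leq Cn^{-1/9}\big(1+F_{n,x}(\lambda')\big). \]
\end{lemma}

\begin{proof}
Given the tree at time $0$, the counting process $Y_x(t)-Y_x(0)$ has intensity $M_x(t)$. It can thus be written $\mathcal P_x(A_x(t))$, where $A_x(t)=\int_0^tM_x$ and $\mathcal P_x$ is a standard Poisson process. By Chernoff's bound, outside an event of probability $o(1/n)$ we have $|\mathcal P_x(a)-a|\leq(a+n^{1/3})^{2/3}$ for all $a\geq0$. For large $n$ this implies $A_x(t)\leq2(\vphi_x(t)+K)+n^{1/3}$, and then $|Y_x(t)-Y_x(0)-A_x(t)|\leq Cn^{-1/9}(n^{1/3}+\vphi_x(t))$. Take a union bound over $x$.
\end{proof}

Consequently, for each $\Lambda$, with probability tending to $1$, for all $x$ and all $\lambda,\lambda'\in\I\cap[-\Lambda,\Lambda]$,
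\begin{equation}\label{Lip}
|F_{n,x}(\lambda')-F_{n,x}(\lambda)|\leq C\big(|\lambda'-\lambda|+n^{-1/9}\big)\big(1+F_{n,x}(\Lambda+1)\big).
\end{equation}
The lemma also shows that every limit of the functions $F_{n,x}$ is convex.

\begin{lemma}[Small subtrees carry a small flux]\label{Small}
For all $\lambda\in\I$ and $\delta>0$,
\[ \lim_{\eta\downarrow0}\limsup_{n\to\infty}\P\big(\exists x\in\cT_n:\ |\Top(x)|\leq\eta n\text{ and }F_{n,x}(\lambda)\geq\delta\big)=0. \]
\end{lemma}

\begin{proof}
Work at time $t_n(\lambda)$ and put $a=\delta bn^{1/3}$. Call a tree \emph{bad} if it has a vertex $x$ with $|\Top(x)|\leq\eta n$ and $\vphi_x\geq a$. Call it \emph{minimal} if it is bad but no child of its root carries a bad subtree. A minimal tree has size at most $\eta n$ and flux at least $a$. Let $p$ and $p_0$ be the probabilities that $\cT$ is bad and minimal, respectively. Then $p_0=\E[(1-p)^N]-(1-p)$, so $p^2/C\leq p_0\leq Cp^2$. Every bad tree contains a minimal one, so by (F2) the probability in the statement is at most $Cnp^2$.

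In $\cT(h)$, let $E_h$ be the event that $\Top(v_0)$ is minimal, that no copy of $\cT$ grafted on $v_1,\dots,v_h$ is bad, that $\omega_1+\dots+\omega_h\leq\eta n$, and that $\zeta_1+\dots+\zeta_h\geq-a/2$. On $E_h$, the only vertex carrying a minimal subtree is $v_0$. So \eqref{M21} and \eqref{Lindley} give
\[ \sum_{h\geq0}\P(E_h)\leq\P\big(|\cT|\leq2\eta n,\ \vphi\geq a/2\big)\leq C\,\P\big(\omega_1\leq3\eta n,\ \zeta_1\geq a/3\big)\leq C\eta^{5/6}n^{-1/2} \]
for large $n$. For the second inequality, fix a possible value $\hat N\geq2$ and ask all grafted trees but one to be single vertices. The third follows from \eqref{56}, since the law of a rescaled step, multiplied by $\sqrt n/\Sigma$, converges to $\Pi_\lambda$ away from the origin.

By Proposition \ref{Levy}, there is $c_0>0$ such that, for small $\eta$, large $n$ and all $h\leq c_0\sqrt{\eta n}$, the two conditions on the sums hold together with probability at least $3/4$. Some grafted tree is bad with probability at most $h\Sigma^2p$. Hence $\P(E_h)\geq p_0/2$ for $0\leq h\leq\min(c_0\sqrt{\eta n},1/(4\Sigma^2p))$, and we obtain
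\[ \min\big(\sqrt\eta\,np^2,\ \sqrt n\,p\big)\leq C\eta^{5/6}. \]
Therefore $\limsup_n np^2\leq C\eta^{1/3}$.
\end{proof}

\subsection{The flux along one branch}

The variable $W_\ell$ has density $g_\ell(\sigma)=\ell(2\pi\sigma^3)^{-1/2}e^{-\ell^2/(2\sigma)}$ on $(0,\infty)$. Let $\ell_*$ have the Rayleigh density $\sqrt{2\pi}\,g_\ell(1)=\ell e^{-\ell^2/2}$. Given $\ell_*$, the \emph{bridge} is the process $(Z,W)$ on $[0,\ell_*]$ conditioned on $W_{\ell_*}=1$. That is, it is continuous at $\ell_*$, and on $[0,\ell]$ for $\ell<\ell_*$ it has density $g_{\ell_*-\ell}(1-W_\ell)/g_{\ell_*}(1)$ with respect to the L\'evy process. For both the L\'evy process and the bridge, we write
\[ R_\ell(\lambda)=Z_\ell(\lambda)-\inf_{[0,\ell]}Z(\lambda). \]
Let $\sigma_1>\sigma_2>\cdots$ be the jumps of the bridge $W$, let $\ell_1,\ell_2,\dots$ be their times, and put $\iota=(\ell_*,(\ell_i,\sigma_i)_{i\geq1})$. For $f\in\cC$, write $f^{[\sigma]}(\lambda)=\sigma^{1/3}f(\sigma^{1/3}\lambda)$.

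Now let $v_0$ be a uniform vertex of $\cT_n$, with ancestral line $v_0,\dots,v_h=\varnothing$. Removing this spine leaves \emph{side trees}, which we rank by decreasing size. Let $\iota_n$ record $h$ and, for each side tree, the distance from $v_0$ to its point of attachment and its size. Distances are multiplied by $\Sigma/\sqrt n$ and sizes by $1/n$. Let $F_n^i\in\cC$ be the flux at the root of the $i$th side tree, rescaled using the size of that tree in place of $n$. Finally, put
\[ P_n(r)=\big(F_{n,v_{\lfloor rh\rfloor}},\ |\Top(v_{\lfloor rh\rfloor})|/n\big)\in\cC\times\R,\qquad0\leq r\leq1. \]

\begin{prop}[One branch]\label{Branch}
We have $(\iota_n,P_n,(F_n^i)_i)\to(\iota,P,(F^i)_i)$ in law, with the Skorokhod topology for $P_n$. Here $P(r)=(R_{r\ell_*},W_{r\ell_*})$ is built from the bridge, and the $F^i$ are i.i.d.\ copies of $F:=R_{\ell_*}$, independent of $\iota$. Moreover
\begin{equation}\label{Pi}
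\Pi_\lambda(\dd x,\dd\sigma)=\P\big(F^{[\sigma]}(\lambda)\in\dd x\big)\frac{\dd\sigma}{\sqrt{2\pi\sigma^3}},
\end{equation}
and there are universal constants $c_\eta(\lambda)$ such that, uniformly in $\ell\leq\ell_*$ and in probability,
\begin{equation}\label{comp}
Z_\ell(\lambda)=\lim_{\eta\downarrow0}\Big(\sum_{i:\,\ell_i\leq\ell,\ \sigma_i>\eta}(F^i)^{[\sigma_i]}(\lambda)-\ell\,c_\eta(\lambda)\Big).
\end{equation}
In particular $P=\Psi(\iota,(F^i)_i)$ for a universal measurable map $\Psi$.
\end{prop}

\begin{proof}
By \eqref{M21},
\[ \P\big(h=j,\ |\Top(v_0)|=k\big)=\frac{\P(|\cT|=k)\,\P(\omega_1+\dots+\omega_j=n-k)}{n\,\P(|\cT|=n)}, \]
and given this event the steps are i.i.d.\ conditioned on $\omega_1+\dots+\omega_j=n-k$. The $\omega_i$ take values in $\varpi\mathbb Z$ and have span $\varpi$. For $j\sim\ell\sqrt n/\Sigma$, Gnedenko's local limit theorem \cite{GK54} gives $n\,\P(\omega_1+\dots+\omega_j=i)=\varpi g_\ell(i/n)+o(1)$, uniformly in $i\in\varpi\mathbb Z$. By (F1) and Scheff\'e's lemma, $|\Top(v_0)|$ is tight and $\Sigma h/\sqrt n$ converges in law to $\ell_*$.

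By the same estimate, for each $r<1$ the first $\lfloor rj\rfloor$ steps have a bounded density with respect to unconditioned steps, and this density converges to that of the bridge. The same is true of the last $\lfloor rj\rfloor$ steps, by reversal. So the walk of Proposition \ref{Levy} converges to the bridge. By \eqref{Lindley} and the continuity of reflection, $P_n$ converges when restricted to finitely many values of $\lambda$. By \eqref{Lip}, $P_n$ is approximated uniformly in $r$ by its linear interpolation on a fine grid of values of $\lambda$. Since the Skorokhod space is Polish, $P_n$ converges in law. In particular $F_{n,\varnothing}\to F$ in law in $\cC$. Given $\iota_n$, the side trees are independent conditioned Galton--Watson trees, so the $F_n^i$ are asymptotically i.i.d.\ copies of $F$, independent of $\iota_n$.

Next, a large step is due to a single side tree. Indeed, a forest of $k$ copies of $\cT$ has size at least $\eta n$ with probability $O(kn^{-1/2})$. As $\E[\hat N]<\infty$, in the event $\{\omega_1\geq\eta n\}$ we may restrict to bounded $\hat N$, at the cost of an arbitrarily small multiple of $n^{-1/2}$. Then one grafted tree has size of order $n$, and the rest of the step is tight and independent of that tree. So with probability tending to $1$, every step with $\omega_i\geq\eta n$ among the first $O(\sqrt n)$ agrees, up to $o(1)$ after rescaling, with the flux and size of one side tree. With (F1), this proves \eqref{Pi}. The bounded densities transfer the statement to $\cT_n$. Hence $\iota_n\to\iota$ jointly with the walk, and in any joint subsequential limit the jump of $Z(\lambda)$ at $\ell_i$ is $(F^i)^{[\sigma_i]}(\lambda)$.

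Finally, remove from the L\'evy process $Z(\lambda)$ its jumps at the times when $W$ jumps by more than $\eta$. What remains is a L\'evy process whose variance at time $1$ is $\Pi_\lambda(x^2;\sigma\leq\eta)$, which tends to $0$ with $\eta$. Call its mean $-c_\eta(\lambda)$. By Doob's inequality, $Z(\lambda)$ is the compensated sum of its jumps, as in \eqref{comp}. This passes to the bridge by absolute continuity on its first and last two thirds. Applying \eqref{comp} for rational $\lambda$ defines $\Psi$, and determines the joint limit law.
\end{proof}

\subsection{Two fluxes on the same tree}

Let $\Psi_1(\iota,(F^i)_i)=R_{\ell_*}$ be the flux at the root produced by $\Psi$.

\begin{prop}[Bivariate uniqueness]\label{Unique}
Let $(F,F')$ be an exchangeable pair in $\cC^2$, each coordinate having the law of $R_{\ell_*}$. Let $(F^i,F'^i)_{i\geq1}$ be i.i.d.\ copies of this pair, independent of $\iota$. If
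\[ \big(\Psi_1(\iota,(F^i)_i),\ \Psi_1(\iota,(F'^i)_i)\big)\overset{(d)}{=}(F,F'), \]
then $F=F'$ almost surely.
\end{prop}

\begin{proof}
Fix $\lambda$. Mark the jumps of the unconditioned subordinator $W$ by independent copies of $(F,F')$, and define $Z$ and $Z'$ from the two sets of marks by \eqref{comp}. By \eqref{Pi}, both $(Z,W)$ and $(Z',W)$ have exponent $\psi_\lambda$. The triple $(Z,Z',W)$ is a L\'evy process with no Gaussian part and with L\'evy measure
\[ \Pi(\dd x,\dd x',\dd\sigma)=\P\big(F^{[\sigma]}(\lambda)\in\dd x,\ F'^{[\sigma]}(\lambda)\in\dd x'\big)\frac{\dd\sigma}{\sqrt{2\pi\sigma^3}}. \]
Its exponent $\chi(s,s',q)$ is smooth on $[0,\infty)^2\times(0,\infty)$, because $\Pi_\lambda(x^ke^{-q\sigma})<\infty$ for all $k\geq2$. Let $R=Z+I$ and $R'=Z'+I'$ be the reflected processes. As there are no negative jumps, $I$ and $I'$ are continuous.

\emph{Step 1: a closed equation for $\chi$.} For $\sigma>0$, the process $(\sigma^{-1/3}Z_{\ell\sqrt\sigma},\sigma^{-1/3}Z'_{\ell\sqrt\sigma},\sigma^{-1}W_{\ell\sqrt\sigma})_\ell$ has the law of the triple with parameter $\sigma^{1/3}\lambda$. Indeed the L\'evy measures agree, and so do the laws of the coordinates by \eqref{scaling}. Under the substitution $\ell\mapsto\ell\sqrt\sigma$, the measure $g_\ell(\sigma)\dd\ell$ becomes $(2\pi\sigma)^{-1/2}\ell e^{-\ell^2/2}\dd\ell$. So conditioning on $W_\ell=\sigma$ and using the hypothesis, we get
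\begin{equation}\label{occ}
\int_0^\infty\E\big[e^{-sR_\ell-s'R'_\ell-qW_\ell}\big]\dd\ell=\Pi\big(\sigma e^{-sx-s'x'-q\sigma}\big)=-\partial_q\chi.
\end{equation}
Write $X_\ell=e^{-sR_\ell-s'R'_\ell-qW_\ell}\leq1$. By It\^o's formula,
\[ X_\ell-1-\chi\int_0^\ell X_u\,\dd u+s\int_0^\ell X_u\,\dd I_u+s'\int_0^\ell X_u\,\dd I'_u \]
is a martingale started from $0$ (the Kella--Whitt martingale \cite{KW92}). The measure $\dd I$ is carried by $\{R=0\}$, and $\dd I'$ by $\{R'=0\}$. Take expectations and let $\ell\to\infty$. With \eqref{occ} and exchangeability, this yields
\begin{equation}\label{key}
\partial_q(\chi^2)=2-2s\,J(s',q)-2s'J(s,q),\qquad\text{where }J(s,q)=\E\int_0^\infty e^{-sR'_\ell-qW_\ell}\,\dd I_\ell.
\end{equation}
In particular $J(\cdot,q)$ is finite and smooth on $[0,\infty)$, so $J_k(q)=\E\int_0^\infty(R'_\ell)^ke^{-qW_\ell}\dd I_\ell$ is finite.

\emph{Step 2: two Taylor coefficients.} Put
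\[ d_1=\tfrac12\,\Pi\big((x-x')^2e^{-q\sigma}\big)\geq0,\qquad d_2=\tfrac14\,\Pi\big((x-x')^2(x+x')e^{-q\sigma}\big)\geq0. \]
The L\'evy--Khintchine formula and exchangeability give
\[ \chi(s,s',q)=\psi_\lambda(s+s',q)-d_1ss'+d_2ss'(s+s')+O\big((s+s')^4\big). \]
By \eqref{scaling}, the coefficients of $ss'$ and $ss'^2$ in $\chi^2$ are therefore $-2\lambda+D_\lambda(q)$ and $1-G_\lambda(q)$, where
\[ D_\lambda(q)=2\sqrt{2q}\,d_1,\qquad G_\lambda(q)=2\sqrt{2q}\,d_2+2\,\partial_s\psi_\lambda(0,q)\,d_1. \]
Extracting the same coefficients from \eqref{key} gives
\begin{equation}\label{flow}
D_\lambda'(q)=4J_1(q),\qquad G_\lambda'(q)=J_2(q)\geq0.
\end{equation}
On the other hand, \eqref{scaling} and the change of variable $\sigma\mapsto\sigma/q$ in $\Pi$ give
\begin{equation}\label{inv}
D_\lambda(q)=q^{1/3}D_{\lambda q^{-1/3}}(1),\qquad G_\lambda(q)=G_{\lambda q^{-1/3}}(1).
\end{equation}

\emph{Step 3: conclusion.} Take first $\lambda=0$. By \eqref{inv}, $G_0$ is constant, so $J_2=0$. This means that $R'=0$ almost everywhere for $\dd I$, so $J_1=0$ as well, and $D_0$ is constant by \eqref{flow}. Since $D_0(q)=q^{1/3}D_0(1)$, we get $D_0=0$. Hence $F(0)=F'(0)$ almost surely, and $G_0=0$.

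Now let $\lambda$ be arbitrary. The map $\lambda'\mapsto G_{\lambda'}(1)$ is continuous by dominated convergence, since $F$ and $F'$ are continuous, nonnegative and nondecreasing. So $G_\lambda(q)\to G_0(1)=0$ as $q\to\infty$, by \eqref{inv}. As $G_\lambda$ is nondecreasing, it is nonpositive. By \eqref{psi1}, this forces $d_1=0$ for large $q$. Thus $F(\sigma^{1/3}\lambda)=F'(\sigma^{1/3}\lambda)$ almost surely for almost every $\sigma$, and continuity completes the proof.
\end{proof}

\subsection{The flux on the whole tree}

\begin{proof}[Proof of Theorem \ref{Main}]
Assume that $H_n\to\be$ in probability. Let $U=(U_u)$ be independent uniform variables on $[0,1]$, indexed by the finite words $u$ of positive integers and independent of everything else.

\emph{Step 1: recursive decomposition.} The empty word corresponds to $\cT_n$. In the tree $\cT_n^u$, distinguish the vertex of depth-first rank $\lfloor U_u|\cT_n^u|\rfloor$. This defines a spine, and side trees $\cT_n^{u1},\cT_n^{u2},\dots$ Let $\iota_n^u$ and $P_n^u$ be the data of Proposition \ref{Branch} for $\cT_n^u$, and let $F_n^u$ be the flux at its root, all rescaled using $|\cT_n^u|$.

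Decompose $\cT_\be$ in the same way. The first spine joins $\pi(U_\varnothing)$ to $\rho$. Its side trees are coded by the excursions of $\be$ above its running minimum, read from $U_\varnothing$ in both directions. By Bismut's decomposition \cite{Bi85}, these excursions have distinct lengths summing to $1$, start at distinct levels, and are independent copies of $\be$ after rescaling. We can thus iterate, and obtain for each $u$ a spine, a subtree of mass $\sigma^u$, and data $\iota^u$, all functions of $(\be,U)$.

Since $H_n\to\be$, any compact subinterval of one of these excursion intervals lies, with probability tending to $1$, in a single discrete side tree, attached at nearly the right height. Distinct excursions give distinct side trees, as their levels differ. Since the lengths sum to $1$, the intervals coding the ranked side trees converge to the ranked excursion intervals. By induction on $u$, we get $\iota_n^u\to\iota^u$ in probability, and the endpoints of each discrete spine converge to those of the continuous one. The map $x_i\mapsto\pi(i/n)$ distorts rescaled distances by $o(1)$. So the image of each discrete spine, parametrized by $[0,1]$, converges uniformly to the continuous spine.

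\emph{Step 2: the limit is a function of $(\be,U)$.} Take a subsequential limit in law of $(\be,U,(P_n^u,F_n^u)_u)$. Given the $\iota_n^u$ of the earlier generations, the trees of generation $k$ are independent conditioned Galton--Watson trees. By Proposition \ref{Branch}, the limit has the following properties:
\begin{itemize}
\item the $\iota^u$ are i.i.d., and for every $k$ the $(F^u)_{|u|=k}$ are i.i.d.\ copies of $F$, independent of $(\iota^u)_{|u|<k}$;
\item $P^u=\Psi(\iota^u,(F^{ui})_i)$ and $F^u=\Psi_1(\iota^u,(F^{ui})_i)$ for every $u$.
\end{itemize}
They determine the law of $(\iota^u,P^u,F^u)_u$, which is therefore universal. (For $\I=[0,\infty)$ it is the restriction of the law obtained for $\I=\R$.) They also show that the subfamilies indexed by the words starting with $1,2,\dots$ are i.i.d.\ copies of the whole family, independent of $\iota^\varnothing$.

As in \cite{AB05}, take two copies $(F^u)_u$ and $(F'^u)_u$ which are conditionally i.i.d.\ given $(\iota^u)_u$. The pair $(F^\varnothing,F'^\varnothing)$ satisfies the hypothesis of Proposition \ref{Unique}, so $F^\varnothing=F'^\varnothing$. Hence $F^\varnothing$ is a measurable function of $(\iota^u)_u$. The same then holds for every $F^u$ and $P^u$.

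So $(\be,U,P_n^u)$ converges in law to $(\be,U,P^u(\be,U))$. Approximating the map $P^u(\cdot)$ in probability by functions that are continuous almost everywhere, we deduce that
\begin{equation}\label{Pconv}
P_n^u\xrightarrow[n\to\infty]{(\P)}P^u(\be,U)\qquad\text{for every }u.
\end{equation}

\emph{Step 3: the field.} Write $P^u=(R^u,W^u)$. If $y$ lies on spine $u$, at a fraction $r\in[0,1)$ of its length from its tip, put $\Phi_y=(R^u(r))^{[\sigma^u]}$. Put $\Phi_\rho=F^\varnothing$, and $\Phi_y=0$ at all other points. These functions are convex by Lemma \ref{Sprinkle}, and \eqref{Pconv} gives $F_{n,\varnothing}\to\Phi_\rho$. Since $\Phi$ vanishes at the leaves other than $\rho$, which are dense, $\Gamma$ contains $\cT_\be\times\{0\}$.

We have $\E[\sum_u(\sigma^u)^2]=\sum_k\E[\sum_i\sigma_i^2]^k<\infty$. So for $\eta>0$, only finitely many spines have $\sigma^u\geq\eta$. On these spines, the Skorokhod convergence \eqref{Pconv} and Step 1 give Hausdorff convergence of the graphs to a compact set. With probability tending to $1$, every vertex off these spines has at most $2\eta n$ descendants. Fix $\Lambda$ and $\delta$. By Lemma \ref{Small}, for small $\eta$ and with probability close to $1$, all these vertices have $F_{n,x}\leq\delta$ up to time $\Lambda$. By \eqref{Pconv}, the same bound holds for $\Phi$ off these spines. Finally, the vertices off these spines become dense in $\cT_\be$, since the spines contain only $O(\sqrt n)$ vertices. So off the spines both graphs are close to $\cT_\be\times\{0\}$. This proves that $\Gamma$ is compact, and the Hausdorff convergence.

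It remains to remove the dependence on $U$. The discrete graphs do not involve $U$, so their limit $\Gamma$ is almost surely unchanged when $U$ is resampled. It is thus a function of $\be$ alone. By the previous paragraph, the fiber of $\Gamma$ over $y$ can only contain $0$, $\Phi_y$, the left limit of $\Phi$ along the spine of $y$, and the terminal value of a spine attached at $y$. This terminal value is the jump of $\Phi$ at $y$. As jumps are nonnegative, $\Phi_y$ is the largest element of the fiber. So $\Phi$ is a function of $\be$ too.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Same}]
By Skorokhod's representation theorem we may assume that $H_n\to\be$. Use the same $U$ for both processes. By Lemma \ref{Small}, it suffices to compare them on one spine $u$. By \eqref{Pconv}, the two discrete paths are uniformly close to $P^u\circ\gamma_n$ and $P^u\circ\gamma_n'$, for time changes $\gamma_n,\gamma_n'$ tending to the identity. These paths have the same second coordinate, so $W^u\circ\gamma_n-W^u\circ\gamma_n'\to0$ uniformly. Since $R^u$ jumps only when the increasing process $W^u$ does, we get $R^u\circ\gamma_n-R^u\circ\gamma_n'\to0$ uniformly.
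\end{proof}

\section{Application to the size of the connected components}

By Lemma \ref{Sprinkle}, the size of a cluster is the rate at which the flux at its root grows. We use this to compare the discrete and continuous clusters at slightly different times.

\begin{proof}[Proof of Corollary \ref{Geom}]
By \eqref{Pconv} and Lemma \ref{Small}, the maximal flux off any given finite set of spines converges in probability to its continuous counterpart. From any subsequence, extract one along which these convergences, those of Steps 1 and 2 above, and the bound of Lemma \ref{Sprinkle} all hold almost surely.

Add to $\cT_\be$ an extra point for each left limit of $\Phi$ at a jump along a spine, and one for the lower end of each spine, carrying the corresponding limit of $\Phi$. This changes neither the connections between the original points nor the masses, because $f\mapsto\partial^-f(\lambda)$ is lower semicontinuous on convex functions. Through the Skorokhod time changes, every point $y$ of a spine is now the limit of a sequence of vertices $x$ with $F_{n,x}\to\Phi_y$, and every sequence of vertices on a fixed spine has such a limit along a subsequence. The time changes match the points of attachment of the spines, since these are jumps of the $W^u$. So for two such sequences, the last common ancestor converges, and the minimum of the flux on the path between them converges to the infimum of $\Phi$ on the limiting segment.

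Write $\bar S_{n,j}=\frac b{2\kappa}n^{-2/3}S_{n,j}$, which is nondecreasing in $\lambda$. We claim that for $\lambda<\lambda''$ in the interior of $\I$,
\begin{equation}\label{final}
S_j(\lambda)\leq\liminf_n\bar S_{n,j}(\lambda)\leq\limsup_n\bar S_{n,j}(\lambda)\leq S_j(\lambda'').
\end{equation}

\emph{Lower bound.} Take at most $j$ points $y_i$ in distinct clusters at time $\lambda$, with $\partial^-\Phi_{y_i}(\lambda)>0$, and vertices $z_i\to y_i$. For $\lambda'<\lambda$ close to $\lambda$, the $z_i$ are eventually full at time $\lambda'$, and Lemma \ref{Sprinkle} gives $\liminf_n\fm_{n,z_i}(\lambda')\geq a_i:=\partial^-\Phi_{y_i}(\lambda')>0$. Suppose that $z_i$ and $z_k$, with $i\neq k$, are in the same cluster at time $\lambda'$ for infinitely many $n$. Every vertex $z$ between them then has $\fm_{n,z}(\lambda')\geq a_i\wedge a_k-o(1)$, hence $F_{n,z}(\lambda)\geq(\lambda-\lambda')(a_i\wedge a_k)-o(1)$. So $y_i$ and $y_k$ are in the same cluster at time $\lambda$, a contradiction. Thus $\liminf_n\bar S_{n,j}(\lambda)\geq\sum_ia_i$, and we let $\lambda'\uparrow\lambda$.

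\emph{Upper bound.} Let $z_1,\dots,z_j$ be the roots of the largest clusters at time $\lambda$. Their rescaled sizes $\fm_{n,z_i}(\lambda)$ are bounded, by Lemma \ref{Sprinkle}. Pass to a subsequence realizing the upper limit, along which they converge to numbers $a_i$, and discard the indices with $a_i=0$. Then $F_{n,z_i}(\lambda'')\geq(\lambda''-\lambda)a_i-o(1)$. So the $z_i$ lie on finitely many spines, and we may assume that $z_i\to y_i$ with $\Phi_{y_i}(\lambda'')>0$.

Group the $y_i$ according to their cluster at time $\lambda''$. For one group, the last common ancestor $z$ of the $z_i$ converges to a point $y$ of that cluster. By \eqref{Lip}, there is $\lambda'\in(\lambda,\lambda'')$ such that, for large $n$, the flux at time $\lambda'$ is positive on the paths from these $z_i$ to $z$. Hence $\fm_{n,z}(\lambda')\geq\sum a_i-o(1)$, where the sum is over the group, and
\[ \partial^-\Phi_y(\lambda'')\geq\frac{\Phi_y(\lambda'')-\Phi_y(\lambda')}{\lambda''-\lambda'}\geq\sum a_i. \]
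Summing over the groups proves \eqref{final}.

It follows that $S_j$ is finite and nondecreasing, and that $\bar S_{n,j}(\lambda)\to S_j(\lambda)$ in probability at each interior point $\lambda$ where $S_j$ is almost surely continuous. This excludes only countably many values. Finally, each component of full vertices is contained in a cluster, and the component of a full vertex $z$ has at least $M_z$ vertices. So both bounds in \eqref{final} also hold for these components.
\end{proof}

\end{document}
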